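\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\add}{\operatorname{add}}
\newcommand{\Sub}{\operatorname{Sub}}
\newcommand{\CM}{\operatorname{CM}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\thick}{\operatorname{thick}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}

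\begin{document}
\title{Noncommutative crepant resolutions which are not connected by mutations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct an isolated hypersurface singularity $R$ of dimension three for which the cluster tilting graph of the stably $2$-Calabi-Yau category $\CM R$ is not connected: there is a cluster tilting module $M$ which cannot be mutated into $R\oplus\Omega M$. The larger exchange graph of Iyama and Wemyss, whose vertices are the reflexive modules giving noncommutative crepant resolutions, has infinitely many components. Moreover, $R$ has two noncommutative crepant resolutions which are not related by mutations even up to Morita equivalence. For the categories $\Sub\Lambda_w$ associated with elements in Coxeter groups, we show that all cluster tilting graphs are connected if and only if the syzygy functor preserves each of their components.
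\end{abstract}

\section*{Introduction}

Let $\mathscr{C}$ be a Frobenius category whose stable category is Hom-finite and $2$-Calabi-Yau. Each nonprojective indecomposable summand of a basic cluster tilting object in $\mathscr C$ can be exchanged in exactly one way \cite{IY}. These mutations are the edges of the cluster tilting graph, and one of the basic questions in cluster tilting theory is whether this graph is connected.

Such Frobenius categories have two principal sources. The first consists of the categories $\Sub\Lambda_w$, where $\Lambda_w$ is the factor of a preprojective algebra given by an element $w$ in a Coxeter group \cite{BIRSc}. Iyama and Reiten \cite{IR} single out the connectedness problem for these categories. They prove that a standard cluster tilting object $M$ can be mutated into $\widetilde\Omega M$, the direct sum of its syzygy and the indecomposable projective objects.

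The second source consists of the categories $\CM R$ of maximal Cohen-Macaulay modules over complete local Gorenstein isolated singularities $R$ of dimension three. Here the endomorphism algebras of cluster tilting objects are noncommutative crepant resolutions (NCCRs for short) in the sense of \cite{V}, see \cite{I}. Iyama and Wemyss \cite{IW} extended mutation to all reflexive modules giving NCCRs, so that a free summand can also be exchanged. Connectedness of the resulting exchange graph would be the noncommutative counterpart of the theorem that crepant resolutions are connected by flops. It holds for terminal singularities \cite{IW2}, and the NCCRs of cones over smooth del Pezzo surfaces are connected by mutations as well \cite{NV}. We refer to \cite{HH} for recent work on general isolated singularities.

For $2$-Calabi-Yau triangulated categories in general, both answers occur. The graph is connected for cluster categories of hereditary algebras and of weighted projective lines \cite{BMRRT,BKL,FG}, and it is not connected for cluster categories of closed surfaces with one puncture \cite{Pl,La}. To our knowledge, no disconnected example was known from either of the two sources above. Our main result answers the question negatively for the second source, both for modules and for algebras.

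\begin{maintheorem}
There is a complete local isolated hypersurface singularity $R$ of dimension three over $\mathbb C$ with the following properties.
\begin{itemize}
\item[(a)] There is a cluster tilting object $M$ in $\CM R$ such that $M$ and $\widetilde\Omega M=R\oplus\Omega M$ lie in different components of the cluster tilting graph.
\item[(b)] The exchange graph of $R$ has infinitely many components.
\item[(c)] There are NCCRs $\Gamma$ and $\Gamma'$ of $R$ such that no iterated mutation of $\Gamma'$ is Morita equivalent to $\Gamma$ or to $\Gamma^{\rm op}$.
\end{itemize}
\end{maintheorem}

Part (c) shows that the components are not accounted for by duality and the action of the class group.

The singularity $R$ has a crepant resolution whose exceptional divisor is a del Pezzo surface $S$ of degree one, with singular points of types $A_1$, $A_2$ and $A_4$. We obtain NCCRs from helices on $S$ whose members have endomorphism algebras $\mathbb C[t]/(t^m)$, and we show that the NCCRs of this form are closed under mutation. Each member of a helix has a rational invariant $\nu$, which depends only on the corresponding $R$-module. A Riemann-Roch inequality shows that mutation can never move $\nu$ across $0$, $\frac13$ or $\frac12$.

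The ingredients have well-known predecessors. For smooth del Pezzo surfaces, the relation between helices and mutations of Calabi-Yau algebras is due to Bridgeland and Stern \cite{BS}, and the method of restricting to an anticanonical curve is that of Kuleshov and Orlov \cite{KO}. Our inequality is of the type introduced by Drezet and Le Potier \cite{DL}. Dao \cite{Da} discovered that the class group of a hypersurface places strong restrictions on its NCCRs.

We do not decide whether the cluster tilting graph of $\Sub\Lambda_w$ is connected. We do prove that if it is disconnected for some $w$, then the phenomenon in (a) occurs for some $w'$. So the problem for these categories is equivalent to extending the theorem of Iyama and Reiten from standard to arbitrary cluster tilting objects.

Section \ref{sc1} collects background material. In Section \ref{sc2} we construct $S$ and $R$, together with four vector bundles which generate the perfect complexes on $S$. Section \ref{sc3} deals with helices and their mutations, and in Section \ref{sc4} we pass from helices to NCCRs. The main result is proved in Section \ref{sc5}. Section \ref{sc6}, which is independent of Sections \ref{sc2}--\ref{sc5}, concerns $\Sub\Lambda_w$.

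\section{Background}\label{sc1}

Except in Section \ref{sc6}, the ground field is $k=\mathbb C$. We write $D=\Hom_k(-,k)$. The category of perfect complexes on a scheme $X$ is denoted by $\per X$, and the thick subcategory generated by an object $E$ by $\thick E$.

\subsection{Cluster tilting objects}
Let $\mathscr C$ be a Hom-finite Krull-Schmidt $2$-Calabi-Yau ($2$-CY) triangulated category, or a Frobenius category with such a stable category. An object $M$ is \emph{rigid} if $\Ext^1(M,M)=0$, and \emph{cluster tilting} if $\add M=\{X;\ \Ext^1(M,X)=0\}$. The \emph{cluster tilting graph} has the isomorphism classes of basic cluster tilting objects as its vertices. Two of them are joined by an edge when they differ in exactly one indecomposable summand. If $N\oplus X$ and $N\oplus X^*$ are joined in this way, then $X^*$ is the cocone, or the kernel in the Frobenius case, of a minimal right $\add N$-approximation of $X$ \cite{IY}.

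\subsection{Noncommutative crepant resolutions}\label{ssNCCR}
Let $R$ be a complete local Gorenstein isolated singularity of dimension three. A nonzero reflexive $R$-module $M$ \emph{gives an NCCR} if $\End_R(M)$ has finite global dimension and belongs to $\CM R$. The stable category of $\CM R$ is Hom-finite and $2$-CY. The cluster tilting objects in $\CM R$ are exactly the modules which give an NCCR and have $R$ as a summand \cite[Theorem 5.2.1]{I}. Note that such a module is automatically in $\CM R$, being a summand of its endomorphism algebra.

Let $M=N\oplus X$ be a basic module giving an NCCR, with $X$ indecomposable. Its \emph{mutation} at $X$ is $N\oplus X^*$, where $X^*$ is the kernel of a minimal right $\add N$-approximation of $X$. By \cite[Section 6]{IW} this module again gives an NCCR, it agrees with the result of the dual construction, and mutating at $X^*$ gives back $M$. The \emph{exchange graph} of $R$ has the isomorphism classes of basic modules giving NCCRs as vertices and these mutations as edges. It contains the cluster tilting graph of $\CM R$. The mutations of the algebra $\End_R(M)$ are the endomorphism algebras of the mutations of $M$. Throughout, a mutation exchanges one indecomposable summand.

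\subsection{Elliptic curves}\label{ssell}
Let $C$ be an elliptic curve. We use the following facts (see \cite{At,BK}). Rank and determinant give an isomorphism $K_0(C)\simeq\ZZ\oplus\Pic C$. Each indecomposable object in $\per C$ is of the form $V[n]$ with $V$ a semistable sheaf, and some autoequivalence takes it to a torsion sheaf $\OO_{mq}=\OO_C/\OO_C(-mq)$.

The \emph{phase} of $V[n]$ is
\[\phi(V[n])=n+\tfrac1\pi\arg(-\deg V+\sqrt{-1}\,\rk V)\in(n,n+1].\]
The indecomposable objects with phase in $(0,1)$ are the indecomposable vector bundles, and for these the phase is an increasing function of the slope $\deg/\rk$. Let $X$ and $X'$ be indecomposable with $\Hom(X,X')\ne0$. Then $0\le\phi(X')-\phi(X)\le1$. If this difference is $0$ or $1$, then the classes of $X$ and $X'$ in $K_0(C)\otimes\mathbb Q$ are proportional.

\section{Construction of the singularity}\label{sc2}

Fix a smooth cubic $C\subset\mathbb P^2$, a flex $o\in C$, and a point $p\in C$ such that $\OO_C(o-p)$ has infinite order. Blow up eight times in succession, each time at a point of the strict transform of $C$: three times at the point over $o$, and then five times at the point over $p$. Let $\widetilde S$ be the resulting surface. Its Picard group has a basis $h,e_1,\ldots,e_8$, given by the total transforms of a line and of the exceptional curves. The strict transform of $C$, again denoted by $C$, is anticanonical, and $C^2=1$. So $\widetilde S$ is a weak del Pezzo surface of degree one.

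The classes orthogonal to $C$ form a negative definite lattice of type $E_8$, with basis
\[\alpha_0=h-e_1-e_2-e_3,\qquad \alpha_i=e_i-e_{i+1}\quad(1\le i\le7).\]
For $i\ne3$ the class $\alpha_i$ is represented by a smooth rational curve disjoint from $C$, namely the strict transform of the tangent at $o$ or of an exceptional curve. These seven curves form three disjoint chains
\begin{equation}\label{chains}
(\alpha_7,\alpha_6,\alpha_5,\alpha_4),\qquad(\alpha_1,\alpha_2),\qquad(\alpha_0).
\end{equation}
The class $\alpha_3$ restricts to $\OO_C(o-p)$. Hence the kernel of $\Pic\widetilde S\to\Pic C$ is spanned by the seven curves.

No other irreducible curve $\Delta$ satisfies $\Delta\cdot C=0$. Indeed, such a curve would have class $G_+-G_-$, where $G_\pm$ are effective combinations of the seven curves without common component. From $\Delta\cdot G_+\ge0$ we would get $G_+^2\ge0$, so $G_+=0$, which is absurd.

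Let $\sigma:\widetilde S\to S$ be the morphism to the anticanonical model. It contracts the chains \eqref{chains} to rational double points. We identify $C$ with its image, and put $\OO_S(1)=\OO_S(C)=\omega_S^{-1}$. For $L\in\Pic S$ we define
\[\deg L=L\cdot C\qquad\mbox{and}\qquad c(L)=\sigma^*L\cdot\alpha_3 .\]

\begin{lemma}\label{picard}
The restriction $\Pic S\to\Pic C$ is injective, and for $L\in\Pic S\otimes\mathbb Q$ we have $L^2=(\deg L)^2-30\,c(L)^2$.
\end{lemma}

\begin{proof}
The map $\sigma^*$ embeds $\Pic S$ into the orthogonal complement of the seven curves, which meets their span trivially. This proves the first claim. Over $\mathbb Q$ the complement has the orthogonal basis $C$, $G=e_4+\cdots+e_8-5C$. We have $C^2=1$, $C\cdot\alpha_3=0$, $G^2=-30$ and $G\cdot\alpha_3=1$, which gives the formula.
\end{proof}

The anticanonical ring of $S$ is $k[x,y,z,u]/(f)$, where $x,y,z,u$ have degrees $1,1,2,3$ and
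\[f=u^2+z^3+a(x,y)z+b(x,y)\]
is homogeneous of degree $6$ (see \cite[Chapter 8]{Do}). We choose $x$ such that $C=\{x=0\}$, and we define
\[R=k[[x,y,z,u]]/(f+x^7).\]

\begin{propos}\label{threefold}
The ring $R$ is an isolated singularity. There is a projective birational morphism $Y\to\Spec R$, which is an isomorphism over the punctured spectrum, such that $Y$ is regular and $\omega_Y\simeq\OO_Y$. Its exceptional locus is a Cartier divisor isomorphic to $S$, and $\OO_Y(-S)|_S\simeq\OO_S(1)$.
\end{propos}

\begin{proof}
Consider the hypersurface $H=\{f+tx^7=0\}$ in $(\mathbb A^4\setminus\{0\})\times\mathbb A^1$. The group $k^\times$ acts freely on $H$ with weights $(1,1,2,3,-1)$. The map $(tx,ty,t^2z,t^3u)$ identifies $H/k^\times$ with the weighted blow-up of $\{f+x^7=0\}\subset\mathbb A^4$ at the origin. Let $Y$ be its base change to $\Spec R$. The exceptional divisor $\{t=0\}$ is $S$, with conormal bundle $\OO_S(1)$.

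The singular points of $S$ lie outside $C$, so the partial derivative $x^7$ with respect to $t$ does not vanish at them. Thus $H$ is smooth along $\{t=0\}$. All closed points of $Y$ lie on $S$, so $Y$ is regular, and hence so is the punctured spectrum of $R$. Finally, $\omega_Y\simeq\OO_Y(nS)$ for some $n$, and adjunction gives $\omega_S\simeq\OO_S(-n-1)$. Therefore $n=0$.
\end{proof}

We call an object $E$ in $\per S$ a \emph{block} if it is indecomposable and $\Hom(E,E[n])=0$ for all $n\ne0$. A \emph{foundation} is a sequence $(E_1,E_2,E_3,E_4)$ of blocks which generates $\per S$ as a thick subcategory and satisfies $\RHom(E_j,E_i)=0$ for $i<j$. We extend $\deg$ and $c$ to $\per S$ by taking determinants, and we call $(\rk E,\deg E,c(E))$ the \emph{type} of $E$.

The next construction follows the method of \cite{Ku,KKS}.

\begin{propos}\label{first}
There is a foundation $(P_1,P_5,P_3,P_2)$ consisting of vector bundles of types
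\[(1,0,0),\qquad(5,5,1),\qquad(3,6,1),\qquad(2,6,1),\]
where $P_1=\OO_S$ and $\dim\End(P_m)=m$.
\end{propos}

\begin{proof}
\textbf{(i)} Let $(L_1,\ldots,L_n)$ be a full exceptional sequence of line bundles on a smooth projective surface, and blow up a point, with exceptional curve $e$. By Orlov's blow-up formula, for each $i$ the sequence
\[(L_1,\ldots,L_{i-1},L_i(-e),L_i,L_{i+1}(-e),\ldots,L_n(-e))\]
is full exceptional, and so is its twist by $\OO(e)$ (see \cite{Or,HP}). Starting from $(\OO,\OO(h),\OO(2h))$, we obtain the full exceptional sequence of line bundles on $\widetilde S$ with classes
\[0\ \big|\ e_8,\,e_7,\,e_6,\,e_5,\,e_4\ \big|\ h-e_1,\,h-e_2,\,h-e_3\ \big|\ h,\,h+\alpha_0 .\]
Consider one of the four groups, say $L_0,\ldots,L_{m-1}$, and let $\mathscr B_m$ be the thick subcategory which it generates. We have $L_j=L_{j-1}(\Delta_j)$, where $(\Delta_1,\ldots,\Delta_{m-1})$ is empty or one of the chains \eqref{chains}. Further $L_{j-1}\cdot\Delta_j=1$ and $L_j\cdot\Delta_j=-1$, and all other intersection numbers of the $L_a$ with the seven curves vanish. Put $O_j=\OO_{\Delta_j}(-1)\simeq L_j/L_{j-1}$. Then $\RHom(L_a,O_j)$ is $k[-1]$ for $a=j-1$, is $k$ for $a=j$, and is zero otherwise.

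\textbf{(ii)} We construct vector bundles $Q_j$, filtered by $L_0,\ldots,L_j$, such that $\RHom(Q_j,O_i)=0$ for $i\le j$. For such a bundle we have
\begin{equation}\label{QL}
\RHom(Q_j,L_a)\simeq\RHom(Q_j,L_0)\simeq k\qquad(a\le j).
\end{equation}
Let $Q_0=L_0$. Given $Q_{j-1}$, it follows from \eqref{QL} that $\Ext^1(Q_{j-1},L_j)\to\Ext^1(Q_{j-1},O_j)=k$ is bijective. Let $0\to L_j\to Q_j\to Q_{j-1}\to0$ be a nonsplit extension. Then the connecting map $\Hom(L_j,O_j)\to\Ext^1(Q_{j-1},O_j)$ is bijective, so $Q_j$ has the required property.

Put $Q=Q_{m-1}$. By \eqref{QL} the complex $\RHom(Q,Q)$ is concentrated in degree zero and has dimension $m$. For each of the seven curves $\Delta$ we have $\RHom(Q,\OO_\Delta(-1))=0$, so $Q|_\Delta$ is trivial. Since $S$ has rational double points, this implies that $Q=\sigma^*P_m$ for a vector bundle $P_m$ (see \cite[Section 2]{KKS}). A direct summand of $Q$ has a class $\sum n_a[L_a]$ and has degree zero on each $\Delta_j$. So all $n_a$ are equal, and $Q$ is indecomposable. The functor $\sigma^*:\per S\to\per\widetilde S$ is fully faithful. Hence the $P_m$ are blocks with the required orthogonality. Their types are read off from the classes in (i).

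\textbf{(iii)} It remains to prove generation. Let $G\in\per S$. Then $\sigma^*G$ is left orthogonal to all $\OO_\Delta(-1)$, since these have zero derived direct image. Let $X$ be its component in $\mathscr B_m$. The other three components are left orthogonal to $O_1,\ldots,O_{m-1}$, and hence so is $X$. Thus $\RHom(X,L_a)\simeq\RHom(X,L_0)$ for all $a$.

We show that any $X\in\mathscr B_m$ with this orthogonality lies in $\thick Q$, by induction on the total dimension of the cohomology of $\RHom(X,L_0)$. If this is zero, then $X=0$. Otherwise take a nonzero map $X\to L_0[n]$ with $n$ maximal. The kernel of $Q\to L_0$ is filtered by the $L_a$, so the map lifts to $X\to Q[n]$. As $\RHom(Q,L_0)=k$, the total dimension is smaller for the cone of the lift. So $X\in\thick Q$.
\end{proof}

\section{Helices and their mutations}\label{sc3}

For $E\in\per S$ we denote by $\overline E$ its derived restriction to $C$. Since $\omega_S=\OO_S(-C)$, Serre duality gives a triangle
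\begin{equation}\label{restrict}
D\RHom(F,E)[-2]\to\RHom(E,F)\to\RHom(\overline E,\overline F)\to .
\end{equation}
If $E$ is a block, it follows that $\End(E)\simeq\End(\overline E)$. So $\overline E$ is indecomposable, and $\End(E)\simeq k[t]/(t^m)$ with $m=\chi(E,E)$. We write $\phi(E)=\phi(\overline E)$.

\begin{lemma}\label{pair}
Let $E$ and $F$ be blocks with $\RHom(F,E)=0$. Then $\RHom(E,F)\simeq\RHom(\overline E,\overline F)$. This complex is zero if $\phi(F)-\phi(E)\in\ZZ$. Otherwise it is concentrated in the degree $n$ with $0<\phi(F)+n-\phi(E)<1$, and its cohomology is free over $\End(E)$ and over $\End(F)$.
\end{lemma}

\begin{proof}
The isomorphism follows from \eqref{restrict}. If the difference of the phases is not an integer, then the claim on the degree follows from \ref{ssell}. In this case an autoequivalence takes $\overline E$ to some $\OO_{mq}$ and $\overline F$ to a shift of a vector bundle. This shows freeness over $\End(E)$, and the argument for $\End(F)$ is the same.

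Assume that the difference is an integer and that the complex is nonzero. By \ref{ssell} there are integers $(a,b)\ne(0,0)$ such that $\xi=a[E]+b[F]$ restricts to zero in $K_0(C)$. By Lemma \ref{picard}, $\xi$ has rank zero and trivial determinant, so $\chi(\xi,\xi)=0$ by Riemann-Roch. On the other hand $\chi(F,E)=0$ and $\chi(E,F)=\chi(\overline E,\overline F)=0$. So $\chi(\xi,\xi)=a^2\chi(E,E)+b^2\chi(F,F)>0$, a contradiction.
\end{proof}

In the situation of Lemma \ref{pair}, bases of $\Hom(E,F[n])$ over $\End(E)$ and over $\End(F)$ define triangles
\[E^a[-n]\to F\to \mathsf L_EF\to\qquad\mbox{and}\qquad \mathsf R_FE\to E\to F^b[n]\to .\]
By construction $\RHom(E,\mathsf L_EF)=0$, and hence
\[\RHom(\mathsf L_EF,\mathsf L_EF)\simeq\RHom(F,\mathsf L_EF)\simeq\RHom(F,F),\]
compatibly with composition. So $\mathsf L_EF$ is a block, and dually so is $\mathsf R_FE$. If $E,F$ are consecutive members of a foundation, then replacing them by $\mathsf L_EF,E$ or by $F,\mathsf R_FE$ gives another foundation. Shifting a member also does.

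\begin{lemma}\label{serre}
If $(E_1,E_2,E_3,E_4)$ is a foundation, then $\mathsf L_{E_1}\mathsf L_{E_2}\mathsf L_{E_3}E_4\simeq E_4(-1)[2]$. In particular, $(E_4(-1),E_1,E_2,E_3)$ is a foundation.
\end{lemma}

\begin{proof}
Let $F$ be the left hand side, and put $X=F(1)[-2]$. Then $\RHom(X,E_i)\simeq D\RHom(E_i,F)$ for all $i$. This vanishes for $i\le3$, so $X$ lies in $\thick E_4$, which is equivalent to the perfect derived category of the local algebra $\End(E_4)$. A minimal perfect complex over a local ring with nonzero terms in two different degrees has a selfextension of positive degree. As $X$ is a block, we get $X\simeq E_4[s]$ for some $s$. Finally $\RHom(E_4,F)\simeq\RHom(E_4,E_4)$ is concentrated in degree zero, so $s=0$.
\end{proof}

A \emph{helix} is a sequence $\EE=(E_i)_{i\in\ZZ}$ such that $E_{i+4}=E_i(1)$ and $(E_1,\ldots,E_4)$ is a foundation. By Lemma \ref{serre}, any four consecutive members then form a foundation. We call $\EE$ \emph{geometric} if all $\overline{E_i}$ are vector bundles and the slopes $\mu(E_i)=\deg E_i/\rk E_i$ satisfy
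\[\mu(E_1)\le\mu(E_2)\le\mu(E_3)\le\mu(E_4)\le\mu(E_1)+1 .\]
Since $C^2=1$, this says that $\mu(E_i)\le\mu(E_{i+1})$ for all $i$.

\begin{propos}\label{strong}
Let $\EE$ be a geometric helix. Then each $E_i$ is a vector bundle, and $T=E_1\oplus\cdots\oplus E_4$ satisfies $\Ext^l(T,T(n))=0$ for all $l\neq0$ and $n\ge0$.
\end{propos}

\begin{proof}
For $i<j$ the complex $\RHom(\overline{E_i},\overline{E_j})$ is concentrated in degree zero. This is clear if the slopes differ. If they agree, then $j-i<4$ and Lemma \ref{pair} applies.

For $i-3\le j\le i$ the complex $\RHom(E_i,E_j)$ is concentrated in degree zero by the definition of a foundation. Using the triangles $E_{j-4}\to E_j\to\overline{E_j}\to$, we get the same for all $j\ge i-3$ by induction. This is the second claim.

Since $\OO_S(1)$ is ample, it follows that $E_i^\vee\otimes E_i$ has no cohomology sheaves outside degree zero. By the remark on minimal complexes in the proof of Lemma \ref{serre}, $E_i$ is locally a shift of a free module. The shift is constant, and it is zero along $C$.
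\end{proof}

\begin{example}\label{helices}
We construct two geometric helices. The bundles $P_1,P_5,P_3,P_2$ have slopes $0,1,2,3$. If $E$ precedes $F$ in this list, then by Lemma \ref{pair} the complex $\RHom(E,F)$ is concentrated in degree zero, of dimension $\rk E\deg F-\deg E\rk F$. In particular
\[\dim\Hom(P_1,P_3)=6,\qquad\dim\Hom(P_5,P_3)=15,\qquad\dim\Hom(P_5,P_2)=20 .\]

(a) Moving $P_3$ and $P_2$ to the left of $P_5$ gives a foundation $(P_1,U,V,P_5)$, with triangles
\[U\to P_5^3\to P_3\to\qquad\mbox{and}\qquad V\to P_5^4\to P_2\to .\]
The types are
\[(1,0,0),\qquad(12,9,2),\qquad(18,14,3),\qquad(5,5,1).\]
The objects $\overline U$ and $\overline V$ are indecomposable, have cohomology in degree $0$ or $1$, and have positive rank. So they are vector bundles. The slopes are $0,\frac34,\frac79,1$, and we obtain a geometric helix $\EE^{(0)}$.

(b) Moving $P_5$ and $P_1$ to the right of $P_3$ gives a foundation $(P_3,U',V',P_2)$, with triangles
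\[P_1\to P_3^2\to U'\to\qquad\mbox{and}\qquad P_5\to P_3^5\to V'\to .\]
The types are
\[(3,6,1),\qquad(5,12,2),\qquad(10,25,4),\qquad(2,6,1).\]
Here $\overline{U'}$ and $\overline{V'}$ have cohomology in degree $-1$ or $0$ and positive rank, so they are vector bundles. The slopes are $2,\frac{12}5,\frac52,3$, and we obtain a geometric helix $\EE^{(1)}$.
\end{example}

We now show that any member of a geometric helix can be exchanged. By reindexing it is enough to treat $E_4$.

\begin{propos}\label{exchange}
Let $\EE$ be a geometric helix. Then there is an exact sequence of vector bundles
\[0\to E^*\to B\to E_4\to0\]
with $B\in\add(E_2\oplus E_3)$, such that $(E_1,E^*,E_2,E_3)$ or $(E_1,E_2,E^*,E_3)$ is a foundation of a geometric helix.
\end{propos}

\begin{proof}
Let $E$ and $F$ be as in Lemma \ref{pair}, with $\phi(E)\le\phi(F)<\phi(E)+1$. Then we have a triangle $E^a\to F\to\mathsf L_EF\to E^a[1]$, with $a=0$ if the phases agree. Restricting it to $C$, we see that
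\begin{equation}\label{phases}
\phi(F)\le\phi(\mathsf L_EF)<\phi(E)+1 .
\end{equation}

Put $F_4=E_4$, and $F_i=\mathsf L_{E_i}F_{i+1}$ for $i=3,2,1$. Then $F_1\simeq E_0[2]$ by Lemma \ref{serre}. All $\phi(E_i)$ lie in $(0,1)$. So the inequality
\[\phi(F_j)\ge\phi(E_{j-1})+1\]
holds for $j=1$ and fails for $j=4$. Let $j$ be the largest index for which it holds. By descending induction, for $j<i\le4$ we have
\[\phi(E_{i-1})\le\phi(E_4)\le\phi(F_i)<\phi(E_{i-1})+1,\]
so that \eqref{phases} applies to $E_{i-1}$ and $F_i$. In particular $\phi(F_j)<\phi(E_j)+1<2$, and hence $j\ne1$.

Let $E^*=F_j[-1]$. Inserting $E^*$ before $E_j$ in $(E_1,E_2,E_3)$ gives a foundation, and
\[\phi(E_{j-1})\le\phi(E^*)<\phi(E_j).\]
So the corresponding helix is geometric. By the octahedral axiom there is a triangle $E^*\to B\to E_4\to$, where $B$ is an iterated extension of copies of $E_j,\ldots,E_3$. By Proposition \ref{strong} these extensions split, and all three terms are vector bundles.
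\end{proof}

\section{Noncommutative crepant resolutions associated with helices}\label{sc4}

Let $Y$ be as in Proposition \ref{threefold}, and let $\mathcal G\in\per Y$ have derived restriction $G\in\per S$. Since $R$ is complete and $\OO_Y(-S)|_S=\OO_S(1)$, the theorem on formal functions gives, for each $l$, the implication
\begin{equation}\label{formal}
H^l(S,G(n))=0\ \mbox{ for all }n\ge0\quad\Longrightarrow\quad H^l(Y,\mathcal G)=0 .
\end{equation}
Applying this to $\mathcal G(-S)$, we see that $H^0(Y,\mathcal G)\to H^0(S,G)$ is surjective if $H^1(S,G(n))=0$ for all $n\ge1$. Note also that $G=0$ implies $\mathcal G=0$, since all closed points of $Y$ lie on $S$.

Let $E$ be a member of a geometric helix. By Proposition \ref{strong} the groups $\Ext^2(E,E(n))$ vanish for $n\ge1$, so $E$ extends to all infinitesimal neighbourhoods of $S$. By Grothendieck's existence theorem it extends to a vector bundle $\mathcal E$ on $Y$. This extension is unique up to isomorphism, because $\Ext^1(E,E(n))=0$ for $n\ge1$ allows us to lift the identity of $E$. We put
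\[M(E)=H^0(Y\setminus S,\mathcal E).\]
This is a reflexive $R$-module of rank $\rk E$. Since $\mathcal E(-S)$ extends $E(1)$, we have $M(E(1))\simeq M(E)$. So for a geometric helix $\EE$ the module
\[M(\EE)=M(E_1)\oplus M(E_2)\oplus M(E_3)\oplus M(E_4)\]
does not change when $\EE$ is reindexed.

\begin{theorem}\label{nccr}
Let $\EE$ be a geometric helix.
\begin{itemize}
\item[(a)] $M(\EE)$ gives an NCCR, and $M(E_1),\ldots,M(E_4)$ are indecomposable and pairwise nonisomorphic.
\item[(b)] Each mutation of $M(\EE)$ is of the form $M(\EE')$, where $\EE'$ is a geometric helix, and some foundations of $\EE$ and $\EE'$ have three members in common.
\end{itemize}
\end{theorem}

\begin{proof}
\textbf{(a)} Let $T=E_1\oplus\cdots\oplus E_4$ and $\mathcal T=\mathcal E_1\oplus\cdots\oplus\mathcal E_4$. By Proposition \ref{strong} and \eqref{formal} we have $\Ext^l_Y(\mathcal T,\mathcal T)=0$ for $l>0$.

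We claim that $\thick\mathcal T=\per Y$. Let $\mathcal G\in\per Y$ have restriction $G$. Since $T$ is a tilting object in $\per S$, we can assume after a shift that
\[G\in\add T*\add T[1]*\cdots*\add T[s],\]
where $*$ denotes extensions. Let $T'\to G$ be the corresponding map from an object in $\add T$. We have $\Hom(T,G(n)[1])=0$ for $n\ge1$, so this map lifts to $\mathcal T'\to\mathcal G$ with $\mathcal T'\in\add\mathcal T$. The restriction of the cone lies in $\add T[1]*\cdots*\add T[s]$, and is zero if $s=0$. The claim follows by induction on $s$.

Thus $\mathcal T$ is a tilting bundle on the regular scheme $Y$, and $\Gamma=\End_Y(\mathcal T)$ has finite global dimension. Since $\omega_Y\simeq\OO_Y$, Grothendieck duality gives
\[\RHom_R(\Gamma,R)\simeq\RHom_Y(\mathcal T,\mathcal T)=\Gamma .\]
So $\Gamma\in\CM R$. In particular $\Gamma$ is reflexive. The natural map $\Gamma\to\End_R(M(\EE))$ is an isomorphism on the punctured spectrum, and hence it is an isomorphism. So $M(\EE)$ gives an NCCR, and $\add\mathcal T\simeq\add M(\EE)$. The $\mathcal E_i$ are indecomposable and pairwise nonisomorphic, since their restrictions are.

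\textbf{(b)} We may assume that we mutate at $M(E_4)$. Take the sequence in Proposition \ref{exchange}, and let $\EE'$ be the new helix. Put $\mathcal N=\mathcal E_1\oplus\mathcal E_2\oplus\mathcal E_3$ and $N=M(E_1)\oplus M(E_2)\oplus M(E_3)$. The map $B\to E_4$ lifts to a map $\mathcal B\to\mathcal E_4$ with $\mathcal B\in\add\mathcal N$. The lift is surjective by Nakayama's lemma. Its kernel is a vector bundle extending $E^*$, so it is $\mathcal E^*$.

By the proof of (a) for $\EE'$ we have $\Ext^1_Y(\mathcal N,\mathcal E^*)=0$. Hence $\mathcal B\to\mathcal E_4$ is a right $\add\mathcal N$-approximation. Taking sections over $Y\setminus S$, we obtain an exact sequence
\[0\to M(E^*)\to H^0(Y\setminus S,\mathcal B)\to M(E_4).\]
The last map is a right $\add N$-approximation, because $\add\mathcal T\simeq\add M(\EE)$. It is minimal, since $M(E^*)$ is indecomposable and not in $\add N$. So the mutation is $N\oplus M(E^*)=M(\EE')$.
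\end{proof}

\section{Application to components}\label{sc5}

For a nonzero vector bundle $E$ on $S$ we put
\[\nu(E)=\frac{c(E)}{\rk E}\qquad\mbox{and}\qquad \lambda(E)=\frac{\chi(E,E)}{(\rk E)^2}.\]
We have $\Cl R=\Pic Y/\ZZ S$ and $c(\OO_S(1))=0$. So restriction to $S$ induces a homomorphism $c:\Cl R\to\ZZ$. This defines $\nu(X)=c(\det X)/\rk X$ for each nonzero reflexive $R$-module $X$, and
\[\nu(M(E))=\nu(E)\]
for each member $E$ of a geometric helix.

For vector bundles $E$ and $F$ on $S$, let $\delta=c_1(F)/\rk F-c_1(E)/\rk E$. The Riemann-Roch formula on $\widetilde S$ reads
\[\frac{2\chi(E,F)}{\rk E\,\rk F}=\lambda(E)+\lambda(F)+\delta^2+\delta\cdot C .\]
With $d=\mu(F)-\mu(E)$, Lemma \ref{picard} turns this into
\begin{equation}\label{RR}
\frac{2\chi(E,F)}{\rk E\,\rk F}=\lambda(E)+\lambda(F)+d(d+1)-30\big(\nu(E)-\nu(F)\big)^2 .
\end{equation}

We call the elements of $\ZZ+\{0,\frac13,\frac12\}$ \emph{walls}, and the closed intervals between consecutive walls \emph{chambers}.

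\begin{lemma}\label{wall}
Let $E$ be a member of a geometric helix, and let $b$ be a wall. Then either $\nu(E)=b$ and $\mu(E)\in\ZZ$, or
\[30\big(\nu(E)-b\big)^2>\lambda(E).\]
\end{lemma}

\begin{proof}
The bundles $P_1,P_3,P_2$ have $\nu=0,\frac13,\frac12$ and $\lambda=1,\frac13,\frac12$, and their slopes are integers. Tensoring with $\det P_2$ increases $\nu$ by one. Tensoring with $\OO_S(1)$ increases $\mu$ by one and preserves $\nu$. So one of these bundles has a twist $P$ by a line bundle such that
\[\nu(P)=b,\qquad\mu(P)\in\ZZ,\qquad\lambda(P)\ge\tfrac13,\qquad\mu(E)-1<\mu(P)\le\mu(E).\]
Both $\overline E$ and $\overline P$ are indecomposable vector bundles.

If $\Hom(\overline E,\overline P)\ne0$, then $\mu(E)=\mu(P)$, and the classes of $\overline E$ and $\overline P$ in $K_0(C)\otimes\mathbb Q$ are proportional. Lemma \ref{picard} then gives $\nu(E)=\nu(P)$, and we are in the first case.

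Otherwise $\Hom(\overline E,\overline{P(-n)})=0$ for all $n\ge0$. Then any map $E\to P$ vanishes along $C$ to all orders, so $\Hom(E,P)=0$. In the same way $\mu(P)>\mu(E)-1$ gives $\Ext^2(E,P)\simeq D\Hom(P,E(-1))=0$. Thus $\chi(E,P)\le0$. Since $d(d+1)\ge-\frac14$, formula \eqref{RR} yields
\[30\big(\nu(E)-b\big)^2\ge\lambda(E)+\tfrac13-\tfrac14>\lambda(E).\qedhere\]
\end{proof}

\begin{propos}\label{chamber}
Let $\EE$ be a geometric helix. Then there is a unique chamber $I(\EE)$ containing all $\nu(E_i)$. If $X$ is an indecomposable summand of a module in the same component of the exchange graph as $M(\EE)$, then $\nu(X)\in I(\EE)$.
\end{propos}

\begin{proof}
Write $\nu_i=\nu(E_i)$ and $\lambda_i=\lambda(E_i)>0$. For $1\le i<j\le4$ we have $\chi(E_j,E_i)=0$, and $d=\mu(E_i)-\mu(E_j)$ lies in $[-1,0]$. Hence \eqref{RR} gives
\begin{equation}\label{close}
30(\nu_i-\nu_j)^2=\lambda_i+\lambda_j+d(d+1)\le\lambda_i+\lambda_j .
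\end{equation}
If a wall $b$ were strictly between $\nu_i$ and $\nu_j$, then Lemma \ref{wall} would give
\[30(\nu_i-\nu_j)^2\ge30(\nu_i-b)^2+30(\nu_j-b)^2>\lambda_i+\lambda_j,\]
contradicting \eqref{close}. So all $\nu_i$ lie in one chamber.

If $\nu_i=\nu_j$ were a wall, then $d$ would be an integer by Lemma \ref{wall}, and \eqref{close} would read $0=\lambda_i+\lambda_j$. So each end point of the chamber is attained by at most one member of a foundation. Consequently, among any three members of a foundation there is one whose invariant $\nu$ lies in the interior of the chamber. This shows that $I(\EE)$ is unique, and that $I(\EE)=I(\EE')$ in the situation of Theorem \ref{nccr}(b). The last claim now follows from that theorem by induction on the number of mutations.
\end{proof}

We can now prove the theorem stated in the introduction, in the following more precise form.

\begin{theorem}\label{main}
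Let $M=M(\EE^{(0)})$ and $M'=M(\EE^{(1)})$ for the helices in Example \ref{helices}. These modules give NCCRs of $R$, and their indecomposable summands have ranks $1,12,18,5$ and $3,5,10,2$ respectively.
\begin{itemize}
\item[(a)] $M$ and $\widetilde\Omega M$ are cluster tilting objects in $\CM R$. They lie in different components of the exchange graph, and hence of the cluster tilting graph.
\item[(b)] The exchange graph of $R$ has infinitely many components.
\item[(c)] No iterated mutation of $M'$ has a summand of rank one. No iterated mutation of $\End_R(M')$ is Morita equivalent to $\End_R(M)$ or to its opposite.
\end{itemize}
\end{theorem}

\begin{proof}
The values of $\nu$ on the two foundations are $0,\frac16,\frac16,\frac15$ and $\frac13,\frac25,\frac25,\frac12$. So
\[I(\EE^{(0)})=[0,\tfrac13]\qquad\mbox{and}\qquad I(\EE^{(1)})=[\tfrac13,\tfrac12].\]

\textbf{(a)} The module $M$ gives an NCCR and has the summand $M(P_1)=R$. So it is cluster tilting by \ref{ssNCCR}. Then so is $\widetilde\Omega M$, because $\Omega$ is an autoequivalence of the stable category. The indecomposable summand $\Omega M(P_5)$ of $\widetilde\Omega M$ has $c=-1$, so its invariant $\nu$ is negative. Now Proposition \ref{chamber} applies.

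\textbf{(b)} Tensoring $\EE^{(0)}$ with $(\det P_2)^{\otimes n}$ gives a geometric helix with chamber $[n,n+\frac13]$. By Proposition \ref{chamber}, different integers $n$ give different components.

\textbf{(c)} For a module of rank one the invariant $\nu$ is an integer. So the first claim follows from Proposition \ref{chamber}. A nonzero reflexive module has rank one if and only if its endomorphism ring is commutative. Thus $\End_R(M)$ and its opposite have an indecomposable projective module with commutative endomorphism ring, while the iterated mutations of $\End_R(M')$ do not. This property is invariant under Morita equivalence.
\end{proof}

\section{Categories associated with elements in Coxeter groups}\label{sc6}

In this section $k$ is any algebraically closed field. We use the notation of \cite{IR}. Thus $Q$ is a finite connected quiver without oriented cycles, $w$ is an element in its Coxeter group, and $M_{\mathbf w}=M_1\oplus\cdots\oplus M_l$ is the standard cluster tilting object in $\Sub\Lambda_w$ given by a reduced expression $\mathbf w=s_{i_1}\cdots s_{i_l}$. By \cite[Theorem 4.1]{IR}, the objects $M_{\mathbf w}$ and $\widetilde\Omega M_{\mathbf w}$ lie in the same component, in contrast with Theorem \ref{main}(a).

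\begin{theorem}\label{coxeter}
The following are equivalent.
\begin{itemize}
\item[(a)] For all $Q$ and $w$, the cluster tilting graph of $\Sub\Lambda_w$ is connected.
\item[(b)] For all $Q$ and $w$, each basic cluster tilting object $U$ in $\Sub\Lambda_w$ lies in the same component as $\widetilde\Omega U$.
\end{itemize}
\end{theorem}

Let $\mathscr C$ be a Hom-finite Krull-Schmidt $2$-CY triangulated category with a basic cluster tilting object having $n$ indecomposable summands. We recall the following facts.
\begin{itemize}
\item Each rigid object is a summand of a cluster tilting object, and it is cluster tilting if it has $n$ nonisomorphic indecomposable summands. The cluster tilting graph, together with the indecomposable summands of its vertices, is determined by the endomorphism algebra of any one vertex \cite[Section 4]{AIR}.
\item The index with respect to a cluster tilting object $T$ is additive on the triangles whose third map is annihilated by $\Hom(T,-)$ \cite[Proposition 2.2]{Pa}. The indices of the indecomposable summands of a basic cluster tilting object form a basis of $K_0(\add T)$ \cite{DK}.
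\item For $Z$ rigid, $\mathscr C_Z=Z^{\perp_1}/[Z]$ is again $2$-CY triangulated. Its cluster tilting graph is the full subgraph on the cluster tilting objects containing $Z$ \cite{IY}.
\end{itemize}

For $Z$ rigid and $X\in\mathscr C$, a minimal right $\add Z$-approximation of $X[1]$ defines a triangle
\begin{equation}\label{projection}
X\xrightarrow{i}\pi_ZX\to Z'\to X[1]
\end{equation}
with $\pi_ZX\in Z^{\perp_1}$. The next lemma is the compatibility of Bongartz completion with mutation (see \cite{Ca}). We include a short proof, in which we ignore multiplicities of summands.

\begin{lemma}\label{bongartz}
The assignment $U\mapsto Z\oplus\pi_ZU$ takes cluster tilting objects to cluster tilting objects. It fixes those containing $Z$, and it takes adjacent ones to equal or adjacent ones.
\end{lemma}

\begin{proof}
Let $X$ be rigid, and let $g:\pi_ZX\to\pi_ZX[1]$. As $\Hom(\pi_ZX,Z'[1])=0$, we have $g=i[1]g'$ with $g':\pi_ZX\to X[1]$. As $g'i=0$, the map $g'$ factors through $Z'$. Since $\Hom(Z',\pi_ZX[1])=0$, we get $g=0$. So $Z\oplus\pi_ZX$ is rigid.

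Choose a cluster tilting object $V$ containing $Z$, and take indices with respect to $V[-1]$. By \eqref{projection} we have $\ind X=\ind\pi_ZX-\ind Z'$ for all $X$. Hence, if $X$ is rigid with $r$ nonisomorphic indecomposable summands, the indices of the summands of $Z\oplus\pi_ZX$ span a group of rank at least $r$. Taking $r=n$ and $r=n-1$ gives the first and the last claim. Finally $\pi_ZU=U$ if $U$ contains $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{coxeter}]
Clearly (a) implies (b). Assume (b), and let $\mathscr L$ be a component of the cluster tilting graph of $\underline{\Sub}\Lambda_w$. We say that an object \emph{occurs} in $\mathscr L$ if it is a summand of a vertex of $\mathscr L$. If $Z$ and $X$ occur in $\mathscr L$ and $Z\oplus X$ is rigid, then $Z\oplus X$ occurs in $\mathscr L$ by Lemma \ref{bongartz}. So to prove that $M_{\mathbf w}\in\mathscr L$, it is enough to show that each nonprojective $M_t$ occurs in $\mathscr L$.

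\textbf{(i)} Let $Q'$ be obtained from $Q$ by adding a vertex $0$ and one arrow $0\to i_t$. Put $u=s_{i_1}\cdots s_{i_t}$ and
\[\mathbf w'=s_0\,s_{i_1}\cdots s_{i_t}\,s_0\,s_{i_{t+1}}\cdots s_{i_l}.\]
We check that this word is reduced, that is, that the root associated with each letter is positive. Denote the simple roots by $\gamma_i$. The root $u\gamma_0$ is the sum of $\gamma_0$ and a nonempty sum of positive roots of $Q$. For each letter after the first, the associated root has one of the forms
\[s_0\beta,\qquad s_0u\gamma_0,\qquad s_0(\beta+a\,u\gamma_0),\]
where $\beta$ is a root associated with a letter of $\mathbf w$, and $a\ge0$. Each of these has a positive coefficient at some vertex of $Q$, and hence is positive.

\textbf{(ii)} Let $\mathscr C'=\underline{\Sub}\Lambda_{w'}$. Let $Z$ and $M_t'$ be the summands of $M_{\mathbf w'}$ corresponding to the first letter $s_0$ and to the letter $s_{i_t}$. The stable endomorphism algebra of a standard cluster tilting object is the Jacobian algebra of an explicit quiver with potential, see \cite[Theorem III.4.1]{BIRSc} and \cite[Theorem 6.6]{BIRSm}. For $\mathbf w'$, the quiver is obtained from that for $\mathbf w$ by adding the vertex $Z$ and a single arrow joining it to $M'_t$, and the potential is unchanged. (The second letter $s_0$ gives a projective summand.) It follows that
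\[\End_{\mathscr C'_Z}(M_{\mathbf w'})\simeq\underline{\End}_{\Lambda_w}(M_{\mathbf w}).\]
So we may regard $\mathscr L$ as a component of the cluster tilting graph of $\mathscr C'_Z$, with $M_t$ corresponding to $M'_t$.

\textbf{(iii)} Since there is only one arrow at $Z$, the exchange triangles for $Z$ have middle terms $0$ and $M_t'$. Passing to the opposite category if necessary, we can assume that they are
\[Z\to0\to Z[1]\to Z[1]\qquad\mbox{and}\qquad Z[1]\to M_t'\to Z\to Z[2].\]
The second one shows that $\pi_Z(Z[1])=M'_t$.

Let $U$ be a cluster tilting object in $\mathscr C'$ which contains $Z$ and represents a vertex of $\mathscr L$. By (b) there is a path from $U$ to $U[1]$. Lemma \ref{bongartz} takes it to a path from $U$ to $Z\oplus\pi_Z(U[1])$ all of whose vertices contain $Z$. The last vertex contains $M'_t$. So $M_t$ occurs in $\mathscr L$, as required.
\end{proof}

\begin{thebibliography}{BMRRT}

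\bibitem[AIR]{AIR} T.~Adachi, O.~Iyama and I.~Reiten, \emph{$\tau$-tilting theory}, Compos. Math. \textbf{150} (2014), 415--452.

\bibitem[At]{At} M.~F.~Atiyah, \emph{Vector bundles over an elliptic curve}, Proc. London Math. Soc. (3) \textbf{7} (1957), 414--452.

\bibitem[BKL]{BKL} M.~Barot, D.~Kussin and H.~Lenzing, \emph{The cluster category of a canonical algebra}, Trans. Amer. Math. Soc. \textbf{362} (2010), 4313--4330.

\bibitem[BS]{BS} T.~Bridgeland and D.~Stern, \emph{Helices on del Pezzo surfaces and tilting Calabi-Yau algebras}, Adv. Math. \textbf{224} (2010), 1672--1716.

\bibitem[BIRSc]{BIRSc} A.~Buan, O.~Iyama, I.~Reiten and J.~Scott, \emph{Cluster structures for $2$-Calabi-Yau categories and unipotent groups}, Compos. Math. \textbf{145} (2009), 1035--1079.

\bibitem[BIRSm]{BIRSm} A.~Buan, O.~Iyama, I.~Reiten and D.~Smith, \emph{Mutation of cluster-tilting objects and potentials}, Amer. J. Math. \textbf{133} (2011), 835--887.

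\bibitem[BMRRT]{BMRRT} A.~Buan, R.~Marsh, M.~Reineke, I.~Reiten and G.~Todorov, \emph{Tilting theory and cluster combinatorics}, Adv. Math. \textbf{204} (2006), 572--618.

\bibitem[BK]{BK} I.~Burban and B.~Kreu{\ss}ler, \emph{Derived categories of irreducible projective curves of arithmetic genus one}, Compos. Math. \textbf{142} (2006), 1231--1262.

\bibitem[Ca]{Ca} P.~Cao, \emph{$\mathcal G$-systems}, Adv. Math. \textbf{382} (2021).

\bibitem[Da]{Da} H.~Dao, \emph{Remarks on non-commutative crepant resolutions of complete intersections}, Adv. Math. \textbf{224} (2010), 1021--1030.

\bibitem[DK]{DK} R.~Dehy and B.~Keller, \emph{On the combinatorics of rigid objects in $2$-Calabi-Yau categories}, Int. Math. Res. Not. IMRN (2008), no.~11.

\bibitem[Do]{Do} I.~Dolgachev, \emph{Classical algebraic geometry: a modern view}, Cambridge University Press, 2012.

\bibitem[DL]{DL} J.-M.~Drezet and J.~Le Potier, \emph{Fibr\'es stables et fibr\'es exceptionnels sur $\mathbb P_2$}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{18} (1985), 193--243.

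\bibitem[FG]{FG} C.~Fu and S.~Geng, \emph{On cluster-tilting graphs for hereditary categories}, arXiv:1811.04735.

\bibitem[HH]{HH} W.~Hara and Y.~Hirano, \emph{Stability conditions on noncommutative crepant resolutions of $3$-dimensional isolated singularities}, arXiv:2603.04858.

\bibitem[HP]{HP} L.~Hille and M.~Perling, \emph{Exceptional sequences of invertible sheaves on rational surfaces}, Compos. Math. \textbf{147} (2011), 1230--1280.

\bibitem[I]{I} O.~Iyama, \emph{Auslander correspondence}, Adv. Math. \textbf{210} (2007), 51--82.

\bibitem[IR]{IR} O.~Iyama and I.~Reiten, \emph{$2$-Auslander algebras associated with reduced words in Coxeter groups}, Int. Math. Res. Not. IMRN (2011), no.~8, 1782--1803.

\bibitem[IW]{IW} O.~Iyama and M.~Wemyss, \emph{Maximal modifications and Auslander-Reiten duality for non-isolated singularities}, Invent. Math. \textbf{197} (2014), 521--586.

\bibitem[IW2]{IW2} O.~Iyama and M.~Wemyss, \emph{Tits cone intersections and applications}, preprint.

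\bibitem[IY]{IY} O.~Iyama and Y.~Yoshino, \emph{Mutation in triangulated categories and rigid Cohen-Macaulay modules}, Invent. Math. \textbf{172} (2008), 117--168.

\bibitem[KKS]{KKS} J.~Karmazyn, A.~Kuznetsov and E.~Shinder, \emph{Derived categories of singular surfaces}, J. Eur. Math. Soc. \textbf{24} (2022), 461--526.

\bibitem[KO]{KO} S.~Kuleshov and D.~Orlov, \emph{Exceptional sheaves on del Pezzo surfaces}, Russian Acad. Sci. Izv. Math. \textbf{44} (1995), 479--513.

\bibitem[Ku]{Ku} A.~Kuznetsov, \emph{Derived categories of families of sextic del Pezzo surfaces}, Int. Math. Res. Not. IMRN (2021), no.~12, 9262--9339.

\bibitem[La]{La} S.~Ladkani, \emph{On cluster algebras from once punctured closed surfaces}, arXiv:1310.4454.

\bibitem[NV]{NV} A.~Nordskova and M.~Van den Bergh, \emph{NCCRs of cones over del Pezzo surfaces}, preprint.

\bibitem[Or]{Or} D.~Orlov, \emph{Projective bundles, monoidal transformations, and derived categories of coherent sheaves}, Russian Acad. Sci. Izv. Math. \textbf{41} (1993), 133--141.

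\bibitem[Pa]{Pa} Y.~Palu, \emph{Cluster characters for $2$-Calabi-Yau triangulated categories}, Ann. Inst. Fourier \textbf{58} (2008), 2221--2248.

\bibitem[Pl]{Pl} P.-G.~Plamondon, \emph{Generic bases for cluster algebras from the cluster category}, Int. Math. Res. Not. IMRN (2013), no.~10, 2368--2420.

\bibitem[V]{V} M.~Van den Bergh, \emph{Non-commutative crepant resolutions}, The legacy of Niels Henrik Abel, Springer, 2004, 749--770.

\end{thebibliography}

\end{document}
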